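\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{itheorem}{Theorem}
\renewcommand{\theitheorem}{\Alph{itheorem}}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\cO}{\mathcal O}
\newcommand{\W}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\dq}{\mathsf{dq}}
\newcommand{\DQ}{\mathsf{DQ}}
\newcommand{\ol}{\overline}
\newcommand{\sHom}{\mathscr H\!om}
\newcommand{\sEnd}{\mathscr E\!nd}
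\newcommand{\mmod}{\text{-}\mathrm{mod}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Hilb}{Hilb}

\begin{document}

\title{Homological mirror symmetry for the fibers of a Lagrangian fibration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study homological mirror symmetry near an arbitrary fiber of a projective
holomorphic Lagrangian fibration, taking as A-branes the deformation
quantization modules supported on the fiber. We show that each block of this
category is derived equivalent, compatibly with the natural $t$-structures, to
the finite length modules over a twisted noncommutative crepant resolution of a
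symplectic singularity. Nothing is assumed about the singularities of the
fiber, and neither a dual fibration nor a group action is needed.

When the fiber is reduced, we show that its mirror is always hypertoric. After
a finite extension of scalars, each block is derived equivalent to coherent
sheaves on the core of a hypertoric orbifold. The natural $t$-structure comes
from a tilting sum of line bundles with Koszul endomorphism algebra.
\end{abstract}

\maketitle

\section{Introduction}

The Strominger--Yau--Zaslow picture predicts that the mirror of a Lagrangian
torus fibration is a moduli space of local systems on its fibers. The
difficulty lies at the singular fibers. In holomorphic symplectic geometry,
these include compactified Jacobians of arbitrary curves on K3 surfaces, global
nilpotent cones and quotients of affine Springer fibers.

McBreen and Webster \cite{MW} worked out one family of examples completely.
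Their A-side is the central fiber of a Dolbeault hypertoric manifold, a union
of toric varieties, and their A-branes are modules over a deformation
quantization, or {\bf DQ-modules}. They found by direct calculation that the
mirror is a hypertoric variety. They also found that the abelian category of
DQ-modules corresponds to modules over a Koszul noncommutative resolution, the
endomorphism algebra of a sum of line bundles. In this paper we show that a
noncommutative resolution appears for every fiber of every projective
Lagrangian fibration, and that a hypertoric mirror appears for every reduced
fiber.

Let $\fD$ be a connected holomorphic symplectic manifold of dimension $d=2n$.
Let $q\colon\fD\to B$ be a {\bf projective Lagrangian fibration}, that is, a
projective surjection to a complex manifold with connected Lagrangian fibers.
Fix a fiber $\fC=q^{-1}(0)$. Let $\W$ be the canonical quantization of $\fD$
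\cite{PS}, or any other quantization which is admissible in the sense of
Definition \ref{def:adm}. Let $\K$ be a finite extension of $\C((\hbar))$.

On the A-side we take the $\K$-linear abelian category of coherent
$\W$-modules supported on $\fC$, with $\hbar$ inverted. Its objects have finite
length, so it is a direct sum of {\bf blocks}. For a block $\fb$, let
$\DQ_\fb$ be the dg category of bounded complexes of $\W[\hbar^{-1}]$-modules
with cohomology in $\fb$. We call $\fb$ {\bf split} if all of its simple
objects have endomorphism ring $\K$.

On the B-side, a {\bf symplectic singularity} is a complete local normal
$\K$-algebra $R$, with residue field finite over $\K$, whose regular locus
carries a symplectic form that extends to every resolution. A {\bf twisted
noncommutative crepant resolution} of $R$ is a finite $R$-algebra $A$ which is
maximal Cohen--Macaulay, has finite global dimension and is Azumaya in
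codimension one \cite{VdB04,SpV}. We write $A\mmod_o$ for the category of
finite length $A$-modules.

\begin{itheorem}\label{thmA}
Every block $\fb$ has finitely many simple objects. There are a symplectic
singularity $R$ of dimension $2n$, a twisted noncommutative crepant resolution
$A$ of $R$, and an equivalence of dg categories
\[ \DQ_\fb\cong D^b(A\mmod_o) \]
which matches the natural $t$-structures.
\end{itheorem}

In particular, each block becomes a finite sum of split blocks after a finite
extension of $\K$. The next result is a version of McKay's relation for the
multiplicities of a Kodaira fiber. We write $\cyc(M)$ for the characteristic
cycle of a DQ-module and $[\fC]$ for the cycle of the scheme-theoretic fiber.

\begin{itheorem}\label{thmB}
Let $\fb$ be a split block with simple objects $L_i$. There are positive
integers $d_i$ such that $\sum_id_i\cyc(L_i)=[\fC]$. If $\fC$ has a component
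of multiplicity one, then $A$ is the endomorphism algebra of a reflexive
$R$-module.
\end{itheorem}

By a {\bf hypertoric orbifold} we mean a stack $\fM=[\mu^{-1}(0)^\theta/G]$.
Here $G$ is a closed subgroup of $\mathbb G_m^N$, possibly disconnected, $\mu$
is its moment map on $T^*\mathbb A^N_\K$, and $\theta$ is a generic stability
parameter. Let $\Coh(\fM)_o$ be the category of coherent sheaves supported over
the cone point of the affinization.

\begin{itheorem}\label{thmC}
Suppose that $\fC$ is reduced and that $\fb$ is split. Then there are a
hypertoric orbifold $\fM$ of dimension $2n$ and an equivalence of dg categories
\[ \DQ_\fb\cong D^b(\Coh(\fM)_o). \]
The natural $t$-structure on the left is the one defined by a tilting generator
on $\fM$ which is a sum of line bundles. The endomorphism algebra of this
generator is Koszul for the conical grading, and its completion is Morita
equivalent to $A$.
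\end{itheorem}

Theorem \ref{thmC} applies, for instance, to the fiber of a Beauville--Mukai
or Hitchin system over any reduced curve, however singular. No toric geometry
is visible on the A-side in that case. The torus action and the conical action
on the mirror are both produced by the proof.

Let us place these results among earlier ones. For smooth fibers, the Fourier
transform of DQ-modules goes back to Arinkin \cite{Ar02}; see also
\cite{ABP}. For singular fibers, the results we know concern particular
spaces. They include nodal curves \cite{BKap}, hypertoric manifolds
\cite{MW,GMW}, the Painlev\'e surfaces \cite{BHOS}, the affine Toda system
\cite{JY}, and a certain affine Springer fiber \cite{BBMY}, whose mirror is the
Springer resolution. On the commutative side, Arinkin \cite{Ar13} proved
Fourier--Mukai duality for compactified Jacobians of integral planar curves.
Maulik, Shen and Yin \cite{MSY} have recently applied quantization to
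fibrations which admit such a dual. Our approach does not start from a
candidate mirror. It constructs the mirror from the category of A-branes.

There are also things we do not prove. We work over $\K$ without equivariant
structures, so our theorems do not literally contain the $\C$-linear statements
of \cite{MW}. We make no comparison with Fukaya categories, and we do not
compute the group $G$ from $\fC$. For non-reduced fibers we do not show that
$A$ is graded, or that it comes from a commutative resolution.

\section*{Detailed outline of the argument}

\subsubsection*{Part 1: The Fourier transform is split}
Section \ref{sec:quant} quantizes negative line bundles on $\fD$, and shows
that the resulting modules $P_j$ carry at most one trace up to scale. Section
\ref{sec:family} uses a Quot space to extend a family of quantized smooth
fibers to a family $F$ over a base $T$, whose support is proper over $\fD$. We
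have no control over the singularities of $T$. The family defines a Fourier
transform $\Phi$ with left adjoint $\Psi$.

The central step is Theorem \ref{thm:split}: the identity functor is a direct
summand of $\Phi\Psi$. The Calabi--Yau trace on DQ-modules gives a volume form
on $T$. Integrating against this form gives a second trace on DQ-modules. By
uniqueness the two traces are proportional, and the constant can be computed on
a smooth fiber. This use of a volume form is modelled on work of Kov\'acs
\cite{Ko} and Stafford--Van den Bergh \cite{SV} on rational singularities.

\subsubsection*{Part 2: The mirror algebra}
In Section \ref{sec:blocks} the splitting plays the role of a Reynolds
operator. It shows that the algebra of a block is finite over a Noetherian
center. In Section \ref{sec:symp} the ample class of $\fD$ gives a
noncommutative deformation of this algebra, and its positivity makes the center
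symplectic. When $\fC$ is reduced, the indecomposable projective modules have
rank one. In Section \ref{sec:reduced} we show that the deformed Cox ring which
they define is governed by a symplectic vector space. This gives Theorem
\ref{thmC}.

\section{Quantization of a Lagrangian fibration}\label{sec:quant}

\subsection{DQ-modules}
All our statements are local near $\fC$. We therefore take $B$ to be a small
ball centered at $0$, and fix a relatively very ample line bundle $\cL$ with
class $\ell\in H^2(\fD,\C)$. The map $q$ is flat, and its smooth fibers are
abelian varieties.

\begin{definition}\label{def:adm}
A DQ-algebroid $\W$ quantizing the symplectic form $\Omega$ is
{\bf admissible} if $\W/\hbar\W$ is the trivial algebroid $\cO_\fD$ and every
smooth fiber supports a {\bf rank one module}. The latter means a coherent
module without $\hbar$-torsion whose reduction modulo $\hbar$ is a line bundle
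on that fiber.
\end{definition}

The canonical quantization is admissible by \cite{PS,DS}, since smooth fibers
have trivial canonical bundle. Write $\K=\C((h))$, where $\hbar$ is a power of
$h$. We extend the scalars of $\W$ to $\C[[h]]$, which gives a DQ-algebroid in
the parameter $h$, and we put $\ol M=M/hM$. For a complex manifold $Z$, let
$\W_Z$ be the external product of $\W$ with $\cO_Z[[h]]$, and let $p,p_\fD$ be
the projections from $\fD\times Z$ to $Z$ and $\fD$. We use the following
results of Kashiwara and Schapira \cite{KS}.

\begin{enumerate}
\item[(DQ1)] The algebroid $\W_Z$ is Noetherian. Its coherent modules are
$h$-complete, also in the derived sense. Direct images with proper support
preserve coherence (Theorems 1.2.5, 1.6.1 and 3.2.1).
\item[(DQ2)] A coherent $\W[h^{-1}]$-module has coisotropic support
(\S2.3).
\item[(DQ3)] For $N\in D^b_{coh}(\W)$ there is a cyclically invariant
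Hochschild trace $R\sHom(N,N)\to\K_\fD[d]$ (\S\S4.1, 6.3). If $M$ has compact
support, integration over $\fD$ then gives $\Tr\colon\Ext^d(M,M)\to\K$. The
resulting pairing of $\Hom(N,M)\otimes\K$ with $\Hom(M,N[d])\otimes\K$ is a
perfect pairing of finite dimensional spaces (\S\S3.3, 6.2).
\item[(DQ4)] Let $\eu(M)\in H^d_{\operatorname{supp}M}(\fD,\K)$ be the trace
of the identity. If the supports of $M$ and $N$ are Lagrangian and have compact
intersection, the Euler characteristic of $R\!\Hom(N,M)\otimes\K$ is
$\int\eu(N)\eu(M)$, up to a universal sign (\S\S4.3, 7.3).
\item[(DQ5)] A rank one module $M$ along a Lagrangian submanifold $E$ is
locally the quotient of $\W$ by the momenta of a Darboux chart (\S6.2). Hence
$R\sHom(M,M)[h^{-1}]=\K_E$.
\end{enumerate}

The trace in (DQ3) is built from differential operators along $\fD$, so its
construction is linear over parameters. Thus for a coherent $\W_Z$-module $F$
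with support proper over $Z$, we have a map
$\Tr\colon Rp_*R\sHom_{\W_Z}(F,F)\to\cO_Z((h))[-d]$ which restricts to $\Tr$
on derived fibers.

If $M$ has compact support and no $h$-torsion, let $\cyc(M)$ be the $n$-cycle
of $\ol M$, and define the {\bf Hilbert polynomial} of $M$ to be that of
$\ol M$. Both depend only on $M[h^{-1}]$, and both are additive. A compact
analytic subset of $\fD$ lies in finitely many fibers. By (DQ2), $M[h^{-1}]$
therefore has finite length.

\subsection{Quantizing line bundles}
Let $\psi\colon\Omega^\bullet_B\to R^\bullet q_*\cO_\fD$ be the map of
$\cO_B$-algebras which sends $df$ to the contraction of the Hamiltonian field
of $q^*f$ with $c_1(\cL)\in H^1(\Omega^1_\fD)$. The first part of the next
lemma is Matsushita's theorem \cite{Ma}; compare the proof in \cite{Sc}.

\begin{lemma}\label{lem:mats}
The map $\psi$ is an isomorphism. The pairing on $R^\bullet q_*\cO_\fD$ induced
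by the Poisson bracket is zero.
\end{lemma}
\begin{proof}
Compose $\psi$ in degree $n$ with multiplication by $\Omega^n$ and with the
trace $R^nq_*\omega_\fD\to\omega_B$. Over the smooth locus, and hence
everywhere, the composite is a nonzero constant times the degree of $\cL$ on a
fiber. The pairing $\Omega^i_B\times\Omega_B^{n-i}\to\omega_B$ is perfect, so
$\psi$ is split injective in every degree. A complement has rank zero. It
vanishes because $R^iq_*\omega_\fD$ is torsion-free \cite{Ta}.

Over a small ball of smooth fibers, $R^iq_*\cO_\fD$ is spanned over $\cO_B$ by
the classes of locally constant cocycles. Functions on $B$ Poisson commute, so
the bracket vanishes there. It vanishes everywhere by torsion-freeness.
\end{proof}

\begin{proposition}\label{prop:P}
After shrinking $B$, there is for each $j\gg0$ a locally free $\W$-module $P_j$
of rank one with $\ol P_j\cong\cL^{-j}\otimes\exp(\alpha_j)$ for some
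$\alpha_j\in H^1(\fD,\cO)$. It is defined over $\C[[\hbar]]$. The Bockstein
differential of $\sEnd(P_j)$ makes $R^\bullet q_*\cO_\fD$ into a complex
isomorphic to the de Rham complex of $B$.
\end{proposition}
\begin{proof}
Work over $\C[[\hbar]]$. On a fine Stein cover, $\W$ is presented by star
products $fg+\frac\hbar2\{f,g\}+\cdots$, isomorphisms
$\varphi_{uv}=1+\hbar\xi_{uv}+\cdots$ and units $a_{uvw}\equiv1\pmod\hbar$
satisfying
\begin{equation}\label{eq:cocycle}
\varphi_{uv}\varphi_{vw}=\operatorname{Ad}(a_{uvw})\varphi_{uw},\qquad
a_{uvw}a_{uwx}=\varphi_{uv}(a_{vwx})a_{uvx}.
\end{equation}
A cochain of units $g_{uv}$ replaces this presentation by
$\operatorname{Ad}(g_{uv})\varphi_{uv}$ and
$g_{uv}\varphi_{uv}(g_{vw})a_{uvw}g_{uw}^{-1}$. If we reach $a=1$, we obtain a
locally free module of rank one, whose reduction is glued by $g$ modulo
$\hbar$.

The $\xi_{uv}$ form a cocycle of vector fields. Cup product with $\xi$ is the
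Bockstein $\delta$ of the sheaf of algebras glued by $\varphi$ modulo
$\hbar^2$, so it is a derivation of $R^\bullet q_*\cO$. Write
$a=1+\hbar b+\cdots$. The $\hbar^2$ term of the first equation in
\eqref{eq:cocycle} gives $\delta^2=\{b,-\}$, which is zero by Lemma
\ref{lem:mats}.

First modify the presentation by lifts of the transition functions of
$\cL^{-j}$. For $f\in\cO_B$ we now have $\delta f=\psi((M_0\pm j)df)$, where
$M_0$ is an endomorphism of $\Omega^1_B$ independent of $j$. On a smaller ball,
$M_0\pm j$ is invertible for $j\gg0$. Its exterior powers then identify the de
Rham complex with $(R^\bullet q_*\cO,\delta)$. In particular
$(H^\bullet(\fD,\cO),\delta)$ is exact in degree two.

Suppose inductively that $\log a=\hbar^mb+O(\hbar^{m+1})$ with $m\geq1$. In
orders $m$ and $m+1$, the second equation in \eqref{eq:cocycle} says that $b$
is a cocycle and that $\delta[b]=0$. Choose a $1$-cocycle $\alpha$ with
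$\delta[\alpha]=-[b]$, and modify by
$g=\exp(\hbar^{m-1}\alpha+\hbar^m\gamma)$. By the Campbell--Hausdorff formula,
the new $\log a$ is
\[ \hbar^m(b+\xi\cup\alpha+\check d\gamma)
+\tfrac12\hbar^{2m-1}\{\alpha_{uv},\alpha_{vw}\}+O(\hbar^{m+1}). \]
The bracket term matters only when $m=1$, and it is a coboundary by Lemma
\ref{lem:mats}. So a suitable $\gamma$ kills the term of order $m$. The same
lemma shows that $\delta$ is unchanged. The product of the successive
modifications converges, and only the first is nontrivial modulo $\hbar$.
\end{proof}

\begin{lemma}\label{lem:serre}
Let $M$ be a coherent $\W_Z$-module, and let $B'\Subset B$ and $Z'\Subset Z$ be
coordinate balls. For $j\gg0$, the sheaf $\sHom(P_j,M)$ has no higher
cohomology on $q^{-1}(B')\times Z'$, and on this set $M$ is a quotient of a
finite sum of copies of the pullback of $P_j$.
\end{lemma}
\begin{proof}
Since $\omega_\fD$ is trivial, relatively ample line bundles have no higher
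direct images. By Castelnuovo--Mumford regularity, the bundle
$\ol P_j^\vee\otimes\cL^{-a}$ is therefore relatively generated when $j>a+n$.
For a coherent $\cO$-module, both claims follow from a partial resolution by
sums of powers of $\cL$. On a compact set the $h$-torsion of $M$ is bounded, so
only finitely many different sheaves $h^aM/h^{a+1}M$ occur. We conclude by
completeness and Nakayama's lemma.
\end{proof}

\subsection{Uniqueness of traces}

\begin{lemma}\label{lem:unique}
For a closed ball $\Delta\subset B$, the space
$H^d_{q^{-1}(\Delta)}(\fD,\sEnd P_j)\otimes\K$ has dimension at most one.
\end{lemma}
\begin{proof}
We may work over $\C[[\hbar]]$. The complex
$X=R\Gamma_{q^{-1}(\Delta)}(\sEnd P_j)$ is derived complete, and hence so is
$N=H^d(X)$. The module $N/(\hbar N+N[\hbar])$ embeds in the cokernel of the
Bockstein $H^{d-1}(X/\hbar)\to H^d(X/\hbar)$. Since $\Delta$ is compact and
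convex, $H^i_\Delta(B,\cO)=0$ for $i\neq n$. By Proposition \ref{prop:P}, the
cokernel is therefore that of
\[ H^n_\Delta(B,\Omega^{n-1}_B)\longrightarrow H^n_\Delta(B,\Omega^n_B), \]
namely $H^{2n}_\Delta(B,\C)=\C$. The derived Nakayama lemma shows that
$N/N[\hbar]$ is cyclic.
\end{proof}

\section{A proper family of quantized tori}\label{sec:family}

Fix a ball $B'\Subset B$ such that $\fC$ is a deformation retract of
$\fD'=q^{-1}(B')$. Let $\dq$ be the category of modules $M[h^{-1}]$ with $M$
coherent and compactly supported in $\fD'$. Let $\DQ$ be the category of
bounded complexes with cohomology in $\dq$. Morphisms to or from objects of
$\DQ$ are always taken after inverting $h$. Each block of $\dq$ is supported on
a single fiber.

Fix a smooth fiber $E\subset\fD'$ and a rank one module on it. This gives an
object $F_\circ\in\dq$, whose Hilbert polynomial we call $\nu$. It remains
simple over every extension of $\K$. By (DQ5),
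$\Ext^*(F_\circ,F_\circ)=H^*(E,\K)$ is an exterior algebra on $d$ generators.
Fix one of the modules $P_j$, call it $P$, such that
$\Ext^{>0}(P,F_\circ)=0$ and $\dim\Hom(P,F_\circ)=r+1>0$.

\subsection{A Quot space}
We follow Grothendieck's construction. Let $\Hilb$ be the set of quotients
$\ol F$ of $\ol P$ with Hilbert polynomial $\nu$ and compact support in $\fD'$.
Using an embedding $\fD\subset\mathbb P^n\times\mathbb P^{n'}$, we regard it as
a subset of a projective Hilbert scheme. The quotients supported over a given
compact subset of $B$ form a compact set.

By compactness we can choose $l\gg0$ and a finite dimensional $\C$-subspace
$V_0\subset\Hom(P_l,P)$ with the following property. For all
$\ol F\in\Hilb$, we have $\Ext^{>0}(\ol P_l,\ol F)=0$, the map
$V_0\to\Hom(\ol P_l,\ol F)$ is onto, and its kernel $z(\ol F)$ generates
$\ker(\ol P\to\ol F)$ near $q^{-1}(\ol{B'})$. Let $\Gr$ be the Grassmannian of
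subspaces of codimension $\nu(l)$ in $V_0$, with tautological bundle
$\mathcal K$. Put
\[ C=\operatorname{coker}(P_l\boxtimes\mathcal K\to P\boxtimes\cO_{\Gr}). \]

Let $Z\subset\Gr$ be open. By a {\bf closed subspace} $Q$ of $Z$ we mean a
coherent quotient algebra $\cO_Q$ of $\cO_Z[[h]]$. Let $S$ be a finite
dimensional local commutative $\K$-algebra. An {\bf $S$-point} of $Q$ is an
$S$-point of $\Gr$ which specializes to a point of $Z$ and on which the ideal
of $Q$ vanishes. When $S=\K_t$ is a field, we call its image $t$ in $\Gr_\K$ a
{\bf rigid point} of $Q$, and take $\K_t$ to be the residue field of $t$.

\begin{proposition}\label{prop:quot}
There are an open set $Z\subset\Gr$ and a closed subspace $Q$ of $Z$ with
underlying set $z(\Hilb)$ such that:
\begin{enumerate}
\item the module $F=C|_{\fD'\times Z}\otimes\cO_Q$ is flat over $\cO_Q$, with
support proper over $Z$;
\item the $S$-points of $Q$ are in natural bijection with the $S$-flat
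quotients of $P\otimes S$ in $\dq$ whose closed fiber has Hilbert polynomial
$\nu$ over the residue field of $S$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $Z_1\subset\Gr$ be the open set over which the support of $C$ misses
$q^{-1}(\partial B')$, and restrict $C$ to $\fD'\times Z_1$. Its support is
then proper over $Z_1$, so $N_j=p_*\sHom(P_j,C)$ is coherent.

There is a $j_0$ such that, for all $j\geq j_0$ and $z=z(\ol F)$, the fiber of
$N_j$ at $z$ is $\Hom(\ol P_j,\ol F)$. Indeed, by Lemma \ref{lem:serre} and the
compactness of $\Gr$, this fiber is a quotient of the cokernel of
$\Hom(\ol P_j,\ol P_l)\otimes z\to\Hom(\ol P_j,\ol P)$. By Serre vanishing for
the bounded family $\Hilb$, this cokernel is $\Hom(\ol P_j,\ol F)$. We may also
assume that $\Ext^{>0}(\ol P_j,\ol F)=0$, so that the fiber has dimension
$\nu(j)$.

Let $I$ be the sum of the Fitting ideals
$\operatorname{Fitt}_{\nu(j)-1}(N_j)$ for $j\geq j_0$. It is coherent by
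(DQ1). Let $Q_1$ be the subspace it defines. The ideal $I$ vanishes in a local
algebra over the stalk at $z$ exactly when every $N_j$ becomes free of rank
$\nu(j)$ over that algebra.

Let $S_0$ be an Artinian quotient of $\cO_{Q_1,z}$, with maximal ideal $\fm$.
Lemma \ref{lem:serre}, applied to a presentation, gives
$\Hom(P_j,C\otimes S_0)=N_j\otimes S_0$ for $j\gg0$. This space has dimension
$\nu(j)\dim S_0$. The surjection
$\operatorname{gr}_\fm S_0\otimes\ol F\to\operatorname{gr}_\fm(C\otimes S_0)$
is therefore bijective. By the local criterion of flatness, $C\otimes\cO_{Q_1}$
is flat at $z$. Flatness modulo $h$ is an open condition, so $z(\Hilb)$ is open
in $Q_1$. Removing the rest of $Q_1$ from $Z_1$ gives $Z$ and $Q$ satisfying
(1).

Now let $F_S$ be a quotient as in (2). The image of $P$ spans a lattice in its
closed fiber, and the reduction of this lattice is some $\ol F\in\Hilb$. By
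Nakayama's lemma, $\Hom(P_j,F_S)$ is free of rank $\nu(j)$ for $j=l$ and for
$j\geq j_0$. It is generated by $V_0$ in the first case, and by $\Hom(P_j,P)$
in the second. We obtain an $S$-point of $\Gr$ specializing to $z(\ol F)$,
together with a surjection $C\otimes S\to F_S$. The module $N_j\otimes S$ has
$\nu(j)$ generators and surjects onto $\Hom(P_j,F_S)$, so it is free. Thus the
point lies in $Q$, and $C\otimes S=F_S$ by comparison of Hilbert polynomials.
Conversely, an $S$-point of $Q$ is recovered from its family as the kernel of
$V_0\otimes S\to\Hom(P_l,F_S)$.
\end{proof}

\subsection{Cutting down the family}

\begin{lemma}\label{lem:T}
There is a closed subspace $T\subset Q$ with the following properties.
\begin{enumerate}
\item The support of $F|_T$ is proper over $\fD'$.
\item For each rigid point $t$ of $T$, the module $F_t$ lies in a single block.
If it is supported on $\fC$, then its cycle over $\K_t$ is $[\fC]$.
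\item Call $t$ {\bf special} if $F_t\cong F_\circ\otimes\K_t$. The set of
special points is finite and nonempty. At each of them, $T$ is smooth of
dimension $d$ and the Kodaira--Spencer map to $\Ext^1(F_t,F_t)$ is bijective.
\end{enumerate}
\end{lemma}
\begin{proof}
The homology class of the $n$-cycle of $\ol F$ is locally constant on $Q$.
Discard the components on which it differs from $[E]$. The group
$H_{2n}(\fD')=H_{2n}(\fC)$ is free on the components of $\fC$, and $[E]$ is
homologous to $[\fC]$. This gives the statement about cycles.

Since $F$ is flat with proper support, there is a coherent sheaf $\mathcal N$
on $Q$ with $\sHom(\mathcal N,\cG)=p_*\sHom(F,F\otimes\cG)$ for coherent $\cG$.
Let $\mathcal J$ be the annihilator of $\bigwedge^2\mathcal N$, and let
$Q'\subset Q$ be defined by the annihilator of $\mathcal J$. Consider an
ordinary or rigid point of $Q$. If $F$ is a nontrivial direct sum over its
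completed local ring, then $\mathcal N$ has a free quotient of rank two there.
Then $\mathcal J$ vanishes there, so the point does not lie in $Q'$. At a rigid
point with $\End(F_t)=\K_t$, on the other hand, $\mathcal J$ is the unit ideal,
so $Q'$ and $Q$ have the same completed local ring.

The decompositions by blocks and by connected components of the support are
canonical, so they extend to all infinitesimal neighborhoods. Hence (2) holds
on $Q'$, and every $\ol F$ in $Q'$ has connected support. Such an $\ol F$ is
supported on a single fiber. Those which meet $q^{-1}(\Delta)$, for a compact
set $\Delta\subset B'$, are thus supported over $\Delta$ and form a compact
set. This gives (1) on $Q'$.

Tensoring $F_\circ$ with rank one local systems gives a family over a formal
disc of dimension $d$, with bijective Kodaira--Spencer map. Applying
$\Hom(P,-)$ to it gives a free module of rank $r+1$. Every nonzero map
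$P\to F_\circ$ is onto, so the projectivization of this module maps to $Q$. For
a surjection $P\to F_\circ$ with kernel $P'$ we have an exact sequence
\[ 0\to\End(F_\circ)\to\Hom(P,F_\circ)\to\Hom(P',F_\circ)
\to\Ext^1(F_\circ,F_\circ)\to0. \]
It shows that this map is bijective on tangent spaces. The source is smooth, so
the map is an isomorphism on completed local rings. Its central fiber
$\Pi\cong\mathbb P^r_\K$ is thus embedded in $\Gr_\K$, and consists of the
points of $Q$ with $F_t\cong F_\circ\otimes\K_t$. By Bertini's theorem we can
choose $r$ Pl\"ucker hyperplanes over $\C[[h]]$ whose intersection meets $\Pi$
transversally. Their intersection with $Q'$ is the required $T$.
\end{proof}

\subsection{The Fourier transform}
From now on $F$ denotes the family over $T$, and we invert $h$ on $T$. By GAGA
and Grothendieck's existence theorem, a compactly supported coherent sheaf on
$T$ is the same as a coherent sheaf on a closed subscheme $Y\subset\Gr_\K$
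contained in $T$. We call such a $Y$ a {\bf projective subscheme} of $T$. Let
$D_c(T)$ be the category of bounded complexes on $T$ with compactly supported
coherent cohomology. Define
\[ \Phi(\cG)=Rp_{\fD*}(F\otimes_{\cO_T}\cG),\qquad
\Psi(M)=\big(Rp_*R\sHom_\W(M,F)\big)^\vee . \]
By (DQ1) and Lemma \ref{lem:T}(1), $\Phi$ maps $D_c(T)$ to $\DQ$. It is left
$t$-exact since $F$ is flat. For the same reason, $\Psi(M)$ is a perfect
complex for any $M\in D^b_{coh}(\W)$, and $\Psi(P_j)$ is a vector bundle for
$j\geq j_0$. The functor $\Psi$ maps $\DQ$ to $D_c(T)$, and the projection
formula gives
\[ \Hom(M,\Phi\cG)=\Hom(\Psi M,\cG). \]
Finally, if $\cG$ is a sheaf, then $\Phi(\cG(a))\in\dq$ for $a\gg0$. This
follows from Serre vanishing on $\Gr$, applied to the $h$-adic graded pieces.

For a projective subscheme $Y$, let $\Sigma(Y)$ be the set of simple objects
which occur in the cohomology of $\Phi\cG$ for some $\cG$ supported on $Y$. It
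depends only on $Y_{\rm red}$. For a rigid point, $\Sigma(t)$ is the set of
constituents of $F_t$.

\begin{lemma}\label{lem:sigma}
The set $\Sigma(Y)$ is finite. If $Y$ is connected, then $\Sigma(Y)=\Sigma(t)$
for every closed point $t\in Y$.
\end{lemma}
\begin{proof}
Let $\cG\in\Coh(Y)$. The Koszul complex of the Pl\"ucker coordinates puts every
twist of $\cG$ in the triangulated envelope of any sufficiently long run of
consecutive twists. So the objects $\Phi(\cO_Y(a))$, $a\in\mathbb Z$, have
finitely many constituents between them. For $a\gg0$, the module
$\Phi(\cG(a))$ is a quotient of a sum of these objects. This proves
finiteness. It also shows that every element of $\Sigma(Y)$ occurs in
$H^0\Phi\cG$ for some $\cG\in\Coh(Y)$.

Choose $j$ such that $\Hom(P_j,-)$ is exact and faithful on the Serre
subcategory generated by $\Sigma(Y)$. For $L\in\Sigma(Y)$, this functor has an
idempotent endomorphism $e_L$ which is nonzero exactly on the objects in which
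$L$ occurs. It acts on the functor
\begin{equation}\label{eq:yoneda}
\cG\mapsto\Hom(P_j,H^0\Phi\cG)=\Hom(\Psi(P_j)|_Y,\cG),\qquad\cG\in\Coh(Y).
\end{equation}
By Yoneda's lemma it acts on the vector bundle $\Psi(P_j)|_Y$. This action is
nonzero and has locally constant rank. If $Y$ is connected, it is therefore
nonzero at every $t$.
\end{proof}

\section{The splitting theorem}

\subsection{A volume form}
Let $s=\dim Z$ and $\mathcal E=Rp_*R\sHom_{\W_Z}(F,F)$. This complex lies in
non-negative degrees, so the action of $\cO_T$ on $F$ gives a map
$\cO_T\to\mathcal E$. Taking first order jets along $Z$ gives a $\W_Z$-linear
Atiyah class $\operatorname{At}\colon F\to F\otimes\Omega^1_Z[1]$. Consider the
composite
\begin{equation}\label{eq:vol}
\cO_T\longrightarrow\mathcal E\xrightarrow{\operatorname{At}^s}
\mathcal E\otimes\omega_Z[s]\xrightarrow{\ \Tr\ }\omega_Z((h))[s-d].
\end{equation}
It induces a functional
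$\int_T\colon H^d_c(T,\cO_T)\to H^s(\Gr,\omega_{\Gr})((h))=\K$. For a perfect
complex $\cG\in D_c(T)$ and $\varepsilon\in\Ext^d(\cG,\cG)$, put
$\Tr_T(\varepsilon)=\int_T\tr(\varepsilon)$.

\begin{lemma}\label{lem:local}
Let $t$ be a $\K$-rational special point, and let
$\varepsilon\in\Ext^d_T(\K_t,\K_t)$. Then
$\Tr_T(\varepsilon)=\pm s!\Tr(\Phi\varepsilon)$, where the sign depends only on
$s$ and $d$.
\end{lemma}
\begin{proof}
Put $c=s-d$. Choose formal coordinates $u_1,\dots,u_d,w_1,\dots,w_c$ on
$\Gr_\K$ at $t$ such that $T=\{w=0\}$. We may take
$\varepsilon=\partial_{u_1}\wedge\dots\wedge\partial_{u_d}$. Then
$\Phi\varepsilon=\pm\alpha_1\cdots\alpha_d$, where
$\alpha_i\in\Ext^1(F_t,F_t)$ are the Kodaira--Spencer classes.

The class $\tr(\varepsilon)$ is represented by the Koszul generator of
$\Ext^d_T(\K_t,\cO_T)$. Thus $\Tr_T(\varepsilon)$ is the residue of the
composite of this generator with \eqref{eq:vol}. For a complex $N$ on $Z$, the
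Koszul resolution identifies $\Hom_Z(\K_t,N[s])$ with
$H^0(N\otimes^L_Z\K_t)$. Under this identification our generator becomes
$dw_1\wedge\dots\wedge dw_c\in\operatorname{Tor}^Z_c(\cO_T,\K_t)$. So we must
apply the derived fiber of \eqref{eq:vol} to this element.

In our coordinates, $F$ is the external product of a flat family over the
$u$-disc with the skyscraper sheaf at $w=0$. Its derived fiber is
$F_t\otimes\bigwedge(dw_1,\dots,dw_c)$, with $dw_k$ in degree $-1$. The algebra
$\operatorname{Tor}^Z_*(\cO_T,\K_t)$ acts on it by multiplication. The Atiyah
class is $\sum\alpha_i\,du_i+\sum\iota_k\,dw_k$, where $\iota_k$ is contraction
with $\partial_{w_k}$. These $s$ coefficients anticommute. The result is
therefore
\[ \pm s!\,\Tr(\alpha_1\cdots\alpha_d)\cdot
\operatorname{str}(\iota_1\cdots\iota_c\,dw_1\cdots dw_c), \]
and the supertrace equals $\pm1$.
\end{proof}

\subsection{Comparison of traces}

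\begin{theorem}\label{thm:split}
The unit $\eta\colon\mathrm{id}\to\Phi\Psi$ on $\DQ$ has a natural retraction
$\rho$.
\end{theorem}
\begin{proof}
For $M\in\DQ$, we regard $\Tr_T$ as a functional on
$\Hom(M,\Phi\Psi M[d])=\Ext^d(\Psi M,\Psi M)$. By (DQ3) it has the form
$v\mapsto\Tr(\rho'_Mv)$ for a unique $\rho'_M\colon\Phi\Psi M\to M$. Both traces
are cyclically invariant, so $\rho'$ is natural. By construction,
\begin{equation}\label{eq:rho}
\Tr(\rho'_M\eta_Me)=\Tr_T(\Psi e)\qquad\text{for all }e\in\Ext^d(M,M).
\end{equation}
It suffices to show that $\rho'\eta$ is invertible.

\emph{Step 1: $\rho'\eta$ is a scalar on $\dq$.} Let $M\in\dq$ be supported
over a closed ball $\Delta\subset B'$. Choose a surjection
$f\colon P_j^{\oplus a}\to M$. The map $\End(M)\to\Hom(P_j^{\oplus a},M)$ is
injective. By duality, each $e\in\Ext^d(M,M)$ has the form $fg$ with
$g\colon M\to P_j^{\oplus a}[d]$. The composite $gf$ is a class with supports
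in $q^{-1}(\Delta)$. Let
\[ x\in H^d_{q^{-1}(\Delta)}(\fD,\sEnd P_j)\otimes\K \]
be its matrix trace. By cyclic invariance, $\Tr(e)$ is obtained from $x$ by
applying the local trace and integrating.

The sheaf $\sEnd P_j$ acts on $\sHom(P_j,F)$. This action sends classes
supported in $q^{-1}(\Delta)$ to classes in $H^d(T,\sEnd\Psi P_j)$ with
supports, and these supports are compact by Lemma \ref{lem:T}(1). By cyclic
invariance again, $\Tr_T(\Psi e)$ is obtained from the image of $x$ by applying
$\int_T\tr$.

Thus $\Tr(e)$ and $\Tr_T(\Psi e)$ are both linear functions of $x$, and the
first is nonzero if $M\neq0$. By Lemma \ref{lem:unique}, the second is a
constant multiple of the first. By \eqref{eq:rho}, $\rho'_M\eta_M$ is a scalar.
Applying this to $M\oplus F_\circ$, we see that the scalar $c$ is independent
of $M$.

\emph{Step 2: $c\neq0$.} All our constructions commute with finite extension of
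$\K$, so we may assume that the special points are rational. Suppose that
$F_\circ\in\Sigma(t)$. Then $F_\circ\otimes\K_t$ is a constituent of $F_t$ with
the same Hilbert polynomial, so $t$ is special. By Lemma \ref{lem:sigma} we can
therefore write
\[ \Psi F_\circ=\cG'\oplus\bigoplus_{t\text{ special}}\cG_t, \]
where $\cG_t$ is supported at $t$ and $F_\circ$ does not occur in $\Phi\cG'$.
Any composite $F_\circ\to\Phi\cG'\to F_\circ$ is then zero. So $\cG'$
contributes nothing to \eqref{eq:rho}.

At a special point, $\Phi\colon\Ext^*(\K_t,\K_t)\to\Ext^*(F_\circ,F_\circ)$ is
a map of exterior algebras which is bijective in degree one. It is therefore
bijective. This says that the counit $\cG_t\to\K_t$ becomes an isomorphism
under $R\!\Hom(-,\K_t)$, so the counit is an isomorphism. It carries
$\Psi\Phi\varepsilon$ to $\varepsilon$. By Lemma \ref{lem:local}, each special
point contributes $\pm s!$ to $c$, always with the same sign. Hence $c\neq0$.

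The same argument applies to shifts of objects of $\dq$. By the five lemma,
$\rho'\eta$ is invertible on all of $\DQ$.
\end{proof}

\section{Blocks as noncommutative resolutions}\label{sec:blocks}

\subsection{First consequences of the splitting}
We will use the following standard consequence of the Artin--Rees lemma. Let
$\cG\in D_c(T)$ be supported on $Y$, and let $Y_a$ be the infinitesimal
neighborhoods of $Y$ in $T$. For a vector bundle $\mathcal V$ on $T$,
\begin{equation}\label{eq:AR}
\Hom(\mathcal V,\cG)=\varinjlim_a\Hom(\mathcal V|_{Y_a},\cG).
\end{equation}

\begin{proposition}\label{prop:heart}\hfill
\begin{enumerate}
\item The natural functor $D^b(\dq)\to\DQ$ is an equivalence.
\item For each block $\fb$ there is a rigid point $t$ such that $\Sigma(t)$ is
the set of all simple objects of $\fb$. In particular this set is finite.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let $M\in\DQ$, and let $f\colon P_j\to M$ with $j\geq j_0$. By
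\eqref{eq:AR}, $\Psi f$ factors through a compactly supported sheaf $\cG$.
Hence $f=\rho\eta f$ factors through $\Phi\cG$. This complex lies in
non-negative degrees, so $f$ factors through $H^0\Phi\cG\in\dq$.

Now let $M,N\in\dq$, and let $e\colon M\to N[i]$ with $i>0$. Let $M_1$ be the
fiber of $e$. By Lemma \ref{lem:serre}, some map $P_j^{\oplus a}\to M_1$ is
onto on $H^0$. It factors through an object $M'\in\dq$, and $M'\to M$ is a
surjection which kills $e$. This is the usual effaceability criterion for (1).

(2) By Lemma \ref{lem:sigma}, $D_c(T)$ is a direct sum of subcategories indexed
by the possible values $\Sigma$ of $\Sigma(t)$. This decomposes $\Phi\Psi$, and
hence writes $\mathrm{id}=\rho\eta$ as a sum of natural endomorphisms
$c_\Sigma$. The sum is finite on each object. On a nonsplit extension of two
simples, $c_\Sigma$ is nilpotent or invertible. So it is invertible either on
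all simples of $\fb$ or on none of them. Choose $\Sigma$ for which it is
invertible. Each simple of $\fb$ is then a summand of a complex whose
constituents lie in $\Sigma$, and so belongs to $\Sigma$. The reverse inclusion
is Lemma \ref{lem:T}(2).
\end{proof}

\subsection{Finiteness over the center}
Fix a block $\fb$ supported on $\fC$. Fix $j$ such that
$\omega=\Hom(P_j,-)$ is exact and faithful on $\fb$, and put $A=\End(\omega)$.
This is a pseudo-compact algebra, and $\fb$ is its category of finite
dimensional discrete modules. There are finitely many simples and their
$\Ext^1$ groups are finite dimensional. So $A$ is topologically generated by
finitely many elements $x_1,\dots,x_k$.

\begin{proposition}\label{prop:finite}
The center $R$ of $A$ is a complete local Noetherian ring, and $A$ is a finite
$R$-module. Moreover $\fb=A\mmod_o$.
\end{proposition}
\begin{proof}
Let $Y$ be the union of the supports of $\Psi L$ for the simples $L\in\fb$. By
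Lemma \ref{lem:T}(2) and Proposition \ref{prop:heart}(1), we have
$\Sigma(Y)\subset\fb$. Put $\mathcal V=\Psi P_j$ and
$\Gamma=\varprojlim_a\End(\mathcal V|_{Y_a})^{\rm op}$. Applying Yoneda's lemma
to \eqref{eq:yoneda} gives a continuous homomorphism
$\iota\colon A\to\Gamma$.

Let $M\in\fb$. By \eqref{eq:AR}, $\Gamma$ acts on
$\Hom(P_j,\Phi\Psi M)=\Hom(\mathcal V,\Psi M)$, naturally in $M$. Its
restriction along $\iota$ is the action of $A$ on $\omega(H^0\Phi\Psi M)$,
since this can be checked on the sheaves $\mathcal V|_{Y_a}$. Define
\[ \varrho\colon\Gamma\to A,\qquad
\varrho(\gamma)_M=\omega(\rho_M)\circ\gamma\circ\omega(\eta_M). \]
This is a map of $A$-bimodules with $\varrho\iota=\mathrm{id}$.

Consider the algebra generated by $k$ generic matrices of size $\nu(j)$ and by
the traces of their products. By Procesi's theorem \cite{Pr}, its ring of
traces $\mathbb S$ is finitely generated, and finitely many monomials span the
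algebra over $\mathbb S$. Map the generic matrices to the $\iota(x_i)$. The
algebras $\Gamma(Y_a,\cO)$ are finite dimensional and the $Y_a$ have the same
reduction. So this map extends to the completion at finitely many maximal
ideals of $\mathbb S$. Its image $\Gamma_0$ is then Noetherian. It is closed by
linear compactness, and so contains $\iota(A)$.

For a left ideal $I\subset A$ we have $\varrho(\Gamma_0\iota(I))=I$. Hence $A$
is Noetherian. The map $\varrho$ sends central elements of $\Gamma$ to $R$, so
finitely many monomials in the $x_i$ span $A$ over $R$. A central subring over
which a Noetherian ring is finite is itself Noetherian \cite{Ei}. Finally, $R$
is pseudo-compact, and has no nontrivial idempotents because $\fb$ is a block.
So it is complete local, and the topology of $A$ is the adic one.
\end{proof}

\subsection{Crepancy}

\begin{theorem}\label{thm:nccr}
The ring $R$ is a normal Gorenstein domain of dimension $d$, and $A$ is a
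twisted noncommutative crepant resolution of $R$.
\end{theorem}
\begin{proof}
Let $R_1\subset R$ be a power series ring over which $R$ is finite. By (DQ3)
and Proposition \ref{prop:heart}(1), the shift $[d]$ is a Serre functor on
$D^b(A\mmod_o)$. A theorem of Iyama and Reiten \cite[Theorem 3.2]{IR} then says
that $\dim R_1=d$, that $A$ is free over $R_1$ and has global dimension $d$,
and that $A\cong\Hom_{R_1}(A,R_1)$ as bimodules.

The localization of $A$ at a prime of $R_1$ of height $c$ has finite global
dimension and injective dimension $c$. So its global dimension is $c$. Thus $A$
is generically semisimple, and is hereditary in codimension one. Its center is
reflexive over $R_1$ and normal in codimension one, hence normal. Being local,
it is a domain.

Pass to the strict henselization of $R$ at a prime of height one. There $A$
becomes a standard hereditary order in a matrix algebra, whose Nakayama
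permutation cycles its simple modules. Since $A$ is symmetric, there is only
one simple module. So $A$ is Azumaya in codimension one.

The reduced trace makes $R$ a summand of $A$, so $R$ is Cohen--Macaulay. Taking
central elements in $A\cong\Hom_R(A,\omega_R)$ gives
$R\cong\Hom_R(A/[A,A],\omega_R)=\omega_R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Take $t$ as in Proposition \ref{prop:heart}(2), and let $d_i$ be the
multiplicity of $L_i\otimes\K_t$ in $F_t$. The relation among cycles is then
Lemma \ref{lem:T}(2).

Suppose that $\cyc(L_i)$ contains a component of $\fC$ of multiplicity one.
Then $L_i$ occurs at most once in $F_{t'}$, for every rigid point $t'$. If
$e_i$ is a primitive idempotent for $L_i$, it follows that $\iota(e_i)$ has
rank at most one everywhere on $Y$. Since $\iota$ is injective, $e_iAe_i$ is
commutative. So $A$ is generically a matrix algebra, in which $e_i$ has rank
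one. The map $A\to\End_R(Ae_i)$ is then an isomorphism in codimension one, and
both sides are reflexive.
\end{proof}

\section{The symplectic form on the mirror}\label{sec:symp}

\subsection{Hochschild classes}
Hochschild groups are taken over $A^e=A\hat\otimes_\K A^{\rm op}$, and
differentials of $R$ are the continuous ones. The ring $A^e$ is a symmetric
order of finite global dimension over $R_1\hat\otimes R_1$. Hence
$R\!\Hom_{A^e}(A,A^e)=\Hom_{R_1}(A,R_1)[-d]\cong A[-d]$. By Van den Bergh
duality \cite{VdB98}, cap product with a class $[A]\in HH_d(A)$ identifies
$HH^i$ with $HH_{d-i}$, for any coefficients.

A class $\gamma\in HH^i(A)$ defines natural classes $\gamma_M\in\Ext^i_A(M,M)$.
Van den Bergh duality with coefficients $\Hom_\K(M,N)$ gives a Serre duality on
$A\mmod_o$. It differs from that of (DQ3) by a unit of $R$. We rescale $[A]$ so
that the two agree. Then
\begin{equation}\label{eq:trace}
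\Tr(\gamma_M)=\tr\big(\gamma\cap[A]\,\big|\,M\big)
\qquad\text{for }\gamma\in HH^d(A),\ M\in A\mmod_o.
\end{equation}

Let $U\subset\Spec R$ be the Azumaya locus. It is regular, and its complement
has codimension at least two. By Morita invariance and the
Hochschild--Kostant--Rosenberg theorem, $HH^*(A)$ restricts on $U$ to
polyvector fields and $HH_*(A)$ restricts to forms. The class $[A]$ restricts
to a volume form $\upsilon$.

When $\fb$ is split, we say that a module has {\bf generic dimension vector} if
the multiplicity of each simple in it is the reduced rank of the corresponding
primitive idempotent.

\begin{lemma}\label{lem:nondeg}
Let $\fb$ be split, and let $M\in A\mmod_o$ have generic dimension vector. The
bivector $\pi$ on $U$ defined by a class $\beta\in HH^2(A)$ is nondegenerate if
and only if $\Tr(\beta_M^n)\neq0$.
\end{lemma}
\begin{proof}
Let $u\in R$ be the reduced trace of $\beta^n\cap[A]\in A/[A,A]$. On $U$ it is
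a nonzero constant multiple of $\langle\pi^n,\upsilon\rangle$. So $\pi$ is
nondegenerate exactly when $u$ is a unit of $R$. Modulo the maximal ideal, the
reduced trace kills the radical of $A$ and sends each idempotent to its rank.
It is therefore the character of $M$. Now apply \eqref{eq:trace}.
\end{proof}

\subsection{The ample class}
The class $\ell\in H^2(\fD,\C)$ acts on every complex of sheaves, and so
defines classes $\ell_M\in\Ext^2(M,M)$.

\begin{lemma}\label{lem:degree}
There is a constant $\kappa\neq0$ such that
$\Tr(\ell_M^n)=\kappa\int_{\cyc M}\ell^n$ for all $M\in\dq$.
\end{lemma}
\begin{proof}
We have $\Tr(\ell^n_M)=\int\ell^n\eu(M)$. The class $\eu(M)$ is a linear
combination of the components of the support of $M$. Let $a_M$ be the
coefficient of a component $X$. Near a general point of $X$, take a rank one
module $N$ along a Lagrangian disc transverse to $X$, and let $a_N$ be its
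coefficient. Computing the Euler characteristic in (DQ4) modulo $h$, we find
that $a_Na_M$ is the multiplicity of $X$ in $\cyc(M)$, up to a universal sign.

This also applies to two transverse discs. Any two discs through a point are
transverse to a third, so $a_N$ depends only on the point. It is constant along
discs and $\fD$ is connected, so it is a nonzero constant.
\end{proof}

\begin{lemma}\label{lem:deform}
The algebra $A$ has a flat pseudo-compact deformation over $\K[[\epsilon]]$
whose first order class $\beta\in HH^2(A)$ satisfies $\beta_M=\pm\ell_M$ for
all $M\in\fb$.
\end{lemma}
\begin{proof}
Represent $\ell$ by a constant \v Cech cocycle. Twisting the algebroid
$\W[h^{-1}]\otimes\K[\epsilon]/\epsilon^m$ by $\exp(\epsilon\ell)$ gives flat
deformations of the category of all $\W[h^{-1}]$-modules. We use the
obstruction theory of \cite{Lo}. The obstruction to lifting a flat object by
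one order lies in $\Ext^2$ of its reduction, and the obstruction to lifting a
morphism lies in $\Ext^1$. The first obstruction for $M$ is $\pm\ell_M$, since
the trivial local lifts fail to glue by exactly this cocycle.

Let $I=\varinjlim M_a$ be the continuous dual of $A$, written as a union of
objects of $\fb$ and regarded as a sheaf. Objects of $\fb$ are coherent with
compact support, so their $\Ext$ groups commute with this colimit. By
Proposition \ref{prop:heart}(1), $\Ext^{>0}(M,I)=0$ for $M\in\fb$. The inverse
system $\Hom(M_a,I)$ has surjective transition maps. Hence $\Ext^{>0}(I,I)=0$
and $\End(I)^{\rm op}=A$.

It follows that $I$ has compatible flat lifts $I_m$, and that the algebras
$\End(I_m)^{\rm op}$ form a flat deformation of $A$. Each $I_m$ is a union of
objects of finite length, and is an injective cogenerator for the twisted
modules of finite length with constituents in $\fb$. So $\Hom(-,I_m)^*$
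identifies these with the finite dimensional discrete modules over the
pseudo-compact algebra $\End(I_m)^{\rm op}$. This equivalence preserves
obstruction classes. For a deformation of algebras, the first obstruction class
of $M$ is $\beta_M$.
\end{proof}

The commutator in this deformation defines a Poisson bracket on $R$, whose
Hamiltonian derivations extend to $A$ \cite[\S2.2]{BG}. On $U$ its bivector
$\pi$ is the one defined by $\beta$, up to a nonzero constant. The next result
completes the proof of Theorem \ref{thmA}. Its second assertion is a version of
Kaledin's holonomicity theorem \cite{Ka06}.

\begin{theorem}\label{thm:symp}
The bracket makes $R$ a symplectic singularity. Every Poisson prime of $R$ has
even height.
\end{theorem}
\begin{proof}
Nondegeneracy can be checked after extending $\K$, so we may assume for this
purpose that $\fb$ is split. Since $\cL$ is relatively ample, Lemmas
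\ref{lem:nondeg}--\ref{lem:deform} show that $\pi$ is nondegenerate on $U$. It
is then nondegenerate on the whole regular locus. Its inverse $\sigma$ is
closed by the Jacobi identity. Up to a unit of $R$, the form $\sigma$ is the
contraction of $\pi^{n-1}$ with $\upsilon$. So it is the restriction of a class
$\tilde\sigma\in HH_2(A)$.

Let $S$ be a local domain essentially of finite type over $R$, and let $A$ act
$R$-linearly on a free $S$-module $N$ of finite rank. Differentiating matrix
entries gives a class in $HH^1(A,\End N\otimes\Omega^1_S)$, which does not
depend on the basis. Cap its square with $\tilde\sigma$ and take the trace. We
obtain a form $\sigma_N\in\Omega^2_S$. This construction commutes with base
change and is additive in short exact sequences. If $R\to S$ is injective and
$N\neq0$, then $\sigma_N$ is generically a nonzero rational multiple of
$\sigma$.

Take $S$ to be the local ring of a divisor on a normal birational model, and
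$N=(A\otimes_RS)/\text{torsion}$. We see that $\sigma$ has no pole along the
divisor. This proves the first assertion.

Let $\fp\neq0$ be a Poisson prime. Take the divisor to be a component of the
exceptional locus of the normalized blowup of $\fp$ which dominates $V(\fp)$.
Let $k$ be its function field. Hamiltonian fields $\xi_f$ lift to this blowup
and are tangent to the divisor. So the identity $\iota_{\xi_f}\sigma=df$
restricts to $k$. After a finite extension, the simple constituents of
$N\otimes k$ are defined over a finite extension $k_0$ of the residue field
$k(\fp)$. By additivity, the restriction of $\sigma$ is pulled back from a form
$\sigma_0$ on $k_0$. Hence $\iota_{\xi_f}\sigma_0=df$ on $k_0$. The bracket on
$k(\fp)$ is therefore nondegenerate, and $\dim R/\fp$ is even.
\end{proof}

Since $\sigma^n$ also extends to resolutions, $R$ has canonical singularities.
In particular they are rational and log terminal.

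\section{Reduced fibers and hypertoric orbifolds}\label{sec:reduced}

Assume from now on that $\fC$ is reduced and that $\fb$ is split. Replace $A$
by its basic algebra, with primitive idempotents $e_i$. The proof of Theorem
\ref{thmB} shows that every $e_i$ has rank one. Hence
\[ e_iAe_j=R(\chi_i-\chi_j) \]
for distinct classes $\chi_i\in\operatorname{Cl}(R)$, one of which we take to
be zero. Here $R(\chi)$ is the reflexive module of class $\chi$. Let $\Lambda$
be the group generated by the $\chi_i$. Put $G=\Spec\K[\Lambda]$ and
$\mathfrak g=\Hom(\Lambda,\K)$. Let $S=\bigoplus_{\chi\in\Lambda}R(\chi)$ be
the Cox ring. It has a homogeneous maximal ideal $\fm_S$ containing $R(\chi)$
for every $\chi\neq0$.

We use one consequence of the minimal model program. On a log terminal affine
scheme, the multisection ring of finitely many Weil divisors is finitely
generated; see \cite{LM} for the case of excellent $\mathbb Q$-schemes. Thus
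$S$ is Noetherian, and Krull's theorem gives $\bigcap_a\fm_S^a=0$.

\subsection{A Poisson Cox ring}
The following is a form of Kaledin's twistor deformation \cite{Ka08}. Let
$z_\xi$, for $\xi\in\mathfrak g$, be the linear coordinates on
$\mathfrak g^*$.

\begin{lemma}\label{lem:cox}
There are a $\Lambda$-graded Poisson algebra $\cS$ containing $\K[[z]]$ in
degree zero and a graded homomorphism $\cS/(z)\to S$ such that:
\begin{enumerate}
\item $\{z_\xi,f\}=\langle\xi,\chi\rangle f$ for $f\in\cS_\chi$;
\item for $\chi=\chi_i-\chi_j$, the module $\cS_\chi$ is flat and complete over
$\K[[z]]$, and $\cS_\chi/(z)=R(\chi)$;
\item the bracket induced on $\cS_0/(z)=R$ is that of Theorem \ref{thm:symp}.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $U'\supset U$ be the open set on which all classes in $\Lambda$ are
$\mathbb Q$-Cartier. Hamiltonian derivations lift to the modules $e_iAe_j$, and
hence to all $R(\chi)$. So the ideals $R(\chi)R(-\chi)$ are Poisson, and the
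complement of $U'$ is defined by Poisson primes. These have height at least
three, because rational surface singularities have finite class group
\cite{Li}. By Theorem \ref{thm:symp} they have height at least four. Therefore
\begin{equation}\label{eq:depth}
H^1(U',N)=H^2(U',N)=0\quad\text{for every maximal Cohen--Macaulay module }N.
\end{equation}

Choose a free subgroup $\Lambda_0\subset\Lambda$ of finite index whose classes
are Cartier on $U'$. Give $\cO_{U'}[[z]][\Lambda_0]$ the product bracket, in
which $\{z_\xi,e^\chi\}=\langle\xi,\chi\rangle e^\chi$. Consider the
Hamiltonians $\langle\log g,z\rangle+f$, where $g$ is a local section of
$\Hom(\Lambda_0,\cO^\times)$ and $f\in(z)^2\cO[[z]]$. Their time-one flows are
graded Poisson automorphisms which fix $z$. Modulo $z$ they send $e^\chi$ to
$g(\chi)e^\chi$.

The Campbell--Hausdorff formula makes the pairs $(g,f)$ into a sheaf of groups.
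It is an inverse limit of successive central extensions of
$\Hom(\Lambda_0,\cO^\times)$ by finite sums of copies of $\cO$. Since
$H^2(U',\cO)=0$, the cocycle defining $\bigoplus_{\chi\in\Lambda_0}R(\chi)$
lifts to this group. Gluing by the lift gives a sheaf of $\Lambda_0$-graded
Poisson algebras on $U'$.

Over $U$, the algebra $S$ is finite \'etale over its $\Lambda_0$-part. So the
deformation and its bracket extend uniquely to $S|_U$. Let $\cS_\chi$ be the
space of sections of degree $\chi$ over $U$. Properties (1) and (3) are clear.
The direct image to $U'$ of the sheaf of degree $\chi$ is locally isomorphic to
$R(\chi)[[z]]$. So (2) follows from the vanishing of $H^1$ in \eqref{eq:depth}.
\end{proof}

\subsection{The leaf through the origin}
Let $\fm\subset\cS$ be the preimage of $\fm_S$, and let $\hat\cS$ be the
$\fm$-adic completion. Since $\bigcap\fm_S^a=0$, all the weights
$\chi_i-\chi_j$ occur in $\hat\cS$.

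We apply the formal version of Weinstein's splitting theorem, whose proof needs
no finiteness. Suppose that $x,y\in\fm$ are homogeneous and that $\{y,x\}$ is a
unit. Integrating along $\{y,-\}$, we can correct $x$ so that $\{y,x\}=1$.
Taylor expansion along the two Hamiltonian derivations then writes $\hat\cS$ as
the ring of power series in $x,y$ over their commutant. The bracket of $\cS$
has rank at most $d+2\dim\mathfrak g$, so this process stops. We obtain
\[ \hat\cS=C[[x_1,\dots,x_N,y_1,\dots,y_N]], \]
where $C$ commutes with the Darboux coordinates $x_a,y_a$, and $\{C,C\}$ lies
in the maximal ideal $\mathfrak n$ of $C$. Let $w_a\in\Lambda$ be the weight of
$x_a$, so that $y_a$ has weight $-w_a$. Put $V=T^*\mathbb A^N$. Killing
$\mathfrak n$ gives a Poisson homomorphism $\tau\colon\hat\cS\to\K[[V]]$. By
Lemma \ref{lem:cox}(1),
\[ z_\xi=\mu_\xi+c_\xi,\qquad
\mu_\xi=\sum_a\langle\xi,w_a\rangle x_ay_a,\qquad c_\xi\in\mathfrak n. \]
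Let $W\subset\mathfrak g^*$ be the span of the $w_a$, and put $m=N-\dim W$.

\begin{lemma}\label{lem:dimension}
We have $m\geq n$.
\end{lemma}
\begin{proof}
Put $\mathcal A=\bigoplus_{i,j}\cS_{\chi_i-\chi_j}$. Give
$\mathcal A[\epsilon]/\epsilon^2$ the matrix product built from
$fg+\frac\epsilon2\{f,g\}$. By Lemma \ref{lem:cox}(1), the elements
$\sum_i(z_\xi-\epsilon\langle\xi,\chi_i\rangle)e_i$ are central. By Lemma
\ref{lem:cox}(2), the quotient $A_1$ by these elements is a flat first order
deformation of $A$. Let $\beta'\in HH^2(A)$ be its class. Its bivector is a
nonzero multiple of $\pi$. So Lemma \ref{lem:nondeg} shows that
\begin{equation}\label{eq:nonzero}
(\beta'_M)^n\neq0\quad\text{whenever $M$ has dimension vector }(1,\dots,1).
\end{equation}
We will construct such an $M$ with $(\beta'_M)^{m+1}=0$.

A functional of weight zero on the cotangent space of $C$ extends to a
$\K[[V]]$-linear derivation $D\colon\hat\cS\to\K[[V]]$. It satisfies
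$D(z_\xi)=\langle\xi,\lambda\rangle$ for some $\lambda\in\mathfrak g^*$. We
claim that these $\lambda$, together with $W$, span $\mathfrak g^*$. Suppose
that $\xi$ is orthogonal to all of them. Then $z_\xi=c_\xi$ has no linear term.
Since $\{C,C\}\subset\mathfrak n$, the derivation $\{z_\xi,-\}$ is zero on
$\fm/\fm^2$. So $\xi$ kills every weight of $\hat\cS$, and $\xi=0$.

We can therefore choose a complement $W''$ to $W$, and derivations $D_\lambda$
as above depending linearly on $\lambda\in W''$. Write
$\chi_i=\chi_i'+\chi_i''$ in $W\oplus W''$.

Number the coordinates so that $w_{m+1},\dots,w_N$ is a basis of $W$. Let $N_i$
be the space of formal series in the monomials $x^s$ with
\[ s\in\mathbb N^m\times\K^{N-m},\qquad\sum_a(s_a+\tfrac12)w_a=\chi_i'. \]
There is exactly one such monomial for each $(s_1,\dots,s_m)$. For
$f\in\cS_{\chi_i-\chi_j}$, define a map from $N_j[\epsilon]/\epsilon^2$ to
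$N_i[\epsilon]/\epsilon^2$ by
\[ \operatorname{Op}(\tau f)+\epsilon\,D_{\chi_j''}(f)\big|_{y=0}. \]
Here $\operatorname{Op}$ is Weyl quantization, with
$y_a\mapsto\epsilon\,\partial/\partial x_a$. Both terms vanish for weight
reasons unless $\chi_i''=\chi_j''$. The series converge, because only finitely
many monomials of a given weight have degree at most one in $y$ and a given
degree in $x_1,\dots,x_m$.

Since $\tau$ is Poisson and $D_\lambda$ is a derivation, these maps define an
action of $\mathcal A[\epsilon]/\epsilon^2$. The element $z_\xi$ acts on the
$i$th summand by $\epsilon\langle\xi,\chi_i'+\chi_i''\rangle$. So the action
factors through $A_1$. The $A$-module $N_*=\bigoplus_iN_i$ thus lifts flatly to
$A_1$, which means that $\beta'_{N_*}=0$.

For $a\leq m$, let $u_a$ be the unique monomial of weight zero in
$\mathfrak g^*$ which is the product of $x_a$ with powers of
$x_{m+1},\dots,x_N$. The $u_a$ act on $N_*$ and commute with $A$, and each
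$N_i$ is free of rank one over $\K[[u_1,\dots,u_m]]$. So $M=N_*/(u)N_*$ has
dimension vector $(1,\dots,1)$. Its Koszul resolution has $m+1$ terms, each a
sum of copies of $N_*$. The natural transformation $\beta'$ vanishes on each
term, so $(\beta'_M)^{m+1}=0$. Comparing with \eqref{eq:nonzero} gives
$m\geq n$.
\end{proof}

\begin{proposition}\label{prop:H}
The algebra $A$ is the completion of the graded algebra
\[ H=\bigoplus_{i,j}\big(\K[V]/(\mu)\big)_{\chi_i-\chi_j}. \]
The group $G$ acts faithfully on $V$, and every nonzero rational
$\xi\in\mathfrak g$ pairs nontrivially with at least two of the $w_a$.
\end{proposition}
\begin{proof}
Let $\chi=\chi_i-\chi_j$. The image of $\tau\colon\cS_\chi\to\K[[V]]_\chi$ is
dense. It is a finite module over the complete local Noetherian ring $\cS_0$,
so it is also closed. Reducing modulo $z$, we obtain a surjection from $A$ to
the completion of $H$.

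The ring $\K[V]^G$ has dimension $2N-\dim W$, and $\mu$ imposes $\dim W$
equations. So the quotient of $R$ obtained in this way has dimension at least
$2m\geq2n$. As $R$ is a domain of dimension $2n$, this quotient is $R$ itself.
Every nonzero ideal of the prime order $A$ meets $R$, so the surjection is
injective.

In particular all the $\chi_i$ are weights of $\K[V]$, so $G$ acts faithfully.
Suppose that $\xi$ pairs nontrivially with $w_a$ alone. Then $x_ay_a\in(\mu)$.
Choose $i,j$ with $\langle\xi,\chi_i-\chi_j\rangle\neq0$. The product of any
two monomials of weights $\pm(\chi_i-\chi_j)$ is divisible by $x_ay_a$. Hence
$e_iHe_jHe_i=0$, which is impossible in a prime ring.
\end{proof}

\subsection{The tilting generator}

\begin{proof}[Proof of Theorem \ref{thmC}]
Choose a generic $\theta$. Let $\mathfrak X=[V^\theta/G]$, and let
$\fM\subset\mathfrak X$ be the zero locus of $\mu$. Both are smooth
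Deligne--Mumford stacks with trivial canonical bundle. We claim that
$\mathscr T=\bigoplus_i\cO(\chi_i)$ is a tilting generator on $\fM$.

For $\chi=\chi_i-\chi_j$, put $C_\chi=R\Gamma(\mathfrak X,\cO(\chi))$. By
Proposition \ref{prop:H} the unstable locus has codimension at least two, so
$H^0(C_\chi)=\K[V]_\chi$. The components of $\mu$ form a regular sequence on
this module, and the quotient has completion $e_iAe_j$. So $H^0(C_\chi)$ is
maximal Cohen--Macaulay over the Gorenstein ring $\K[V]^G$.

By Grothendieck duality, $C_\chi$ is the dual of $C_{-\chi}$ over this ring.
The composite $H^0(C_\chi)\to C_\chi\to H^0(C_{-\chi})^\vee$ is a map of
reflexive modules which is bijective in codimension one. So it is an
isomorphism. It follows that the truncations $\tau^{>0}C_\chi$ and
$\tau^{>0}C_{-\chi}$ are dual to each other.

Suppose that they are nonzero. Consider a generic point of their support. Let
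$c$ be its codimension and $f$ the dimension of the fiber of $\mathfrak X$ over
it. At this point both truncations have finite length and lie in degrees
$[1,f]$. Their duals then lie in degrees $[c-f,c-1]$, so $c\leq2f$. On the
other hand, let $k\geq1$ be the dimension of the stabilizer of the
corresponding closed orbit. Let $N'$ be the number of $w_a$ which are
nontrivial on the identity component of this stabilizer. The slice theorem
gives $c\geq2N'-k$ and $f\leq N'-k$. Hence $c>2f$, a contradiction.

Restricting along the regular sequence $\mu$, we get
$R\!\End_\fM(\mathscr T)=H$. This algebra has finite global dimension because
its completion does. So $\mathscr T$ generates an admissible subcategory of
$D^b(\Coh\fM)$. The stack $\fM$ is connected, has trivial generic stabilizer
and trivial canonical bundle, and is proper over its affinization. Hence a
nonzero admissible subcategory of this kind is the whole category
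\cite{BKR,Ka08}. Restricting to objects supported over the cone point and using
Theorem \ref{thmA} gives the required equivalence.

It remains to prove that $H$ is Koszul. We use Kaledin's argument from
\cite[\S5.5]{BM}. The $\chi_i$ are distinct, so $H$ is positively graded and
$H_0$ is semisimple. The groups $\Ext^k$ between simple modules therefore have
weights at least $k$. The volume form of $\fM$ has weight $2n$, so Serre
duality pairs weight $w$ in $\Ext^k$ with weight $2n-w$ in $\Ext^{2n-k}$. Hence
all weights in $\Ext^k$ equal $k$.
\end{proof}

We end with two questions. In \cite{MW}, the conical grading is mirror to the
weights of a Hodge structure. Theorem \ref{thmC} gives a Koszul grading for
every reduced fiber without any Hodge theory, and one would like to identify it
with a weight grading. For non-reduced fibers, the example in \cite{BBMY}
suggests that $A$ is always Koszul. In a Beauville--Mukai system, we expect the
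blocks of a non-reduced fiber to be mirror to Nakajima quiver varieties.

\end{document}
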